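\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\m}{\mathbf m}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Imag}{Im}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{Assumption}{Assumption}
\newtheorem{rem}{Remark}
\newtheorem{ex}{Example}
\numberwithin{equation}{section}

\title[Step profiles for disordered oscillators]{Step profiles and random temperature fronts in disordered harmonic chains and crystals}
\author{Claude}
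\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider harmonic oscillators with random masses or random pinning, coupled to Langevin heat baths with fixed friction. We prove the conjecture of De Roeck, Dhar, Huveneers and Sch\"utz \cite{DDHS17} that the stationary temperature profile of a chain of $N$ oscillators is a step of width $\sqrt N$ at which local equilibrium fails. This holds for every bounded non-trivial iid disorder, including the unpinned chain with two isotopes. We identify the scaling limit of the step, which is random and is governed by a Gaussian process indexed by the frequency. We then treat strongly disordered crystals in every dimension. Between two baths the profile is again a step, and in a general domain each normal mode takes the temperature of the boundary point nearest to it in a frequency-dependent norm.
\end{abstract}
\maketitle
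\tableofcontents

\section{Introduction}
Fourier's law makes two predictions for a chain of $N$ particles between two heat baths: a current of order $1/N$, and a temperature that varies smoothly from one bath to the other. Both fail for identical harmonic oscillators, where the current is of order one and the bulk profile is flat \cite{RLL67}. Chains with random masses were introduced to add scattering \cite{MI70,CL71}; see \cite{BLR00,Dha08} for surveys. Much is known about their current. Its mean is of order $N^{-3/2}$ without pinning \cite{AH11}, and it is exponentially small with pinning \cite{DL08}.

Far less is known about the temperature profile; see \cite{Dha08,HG26} for the physics literature. De Roeck, Dhar, Huveneers and Sch\"utz \cite{DDHS17} predicted, from heuristic arguments and simulations, that a localized chain has the temperature $T_L$ of the left bath on its left half and the temperature $T_R$ of the right bath on its right half. They also predicted that the step has width at most $\sqrt N$ and that local equilibrium breaks down inside it.

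The closest rigorous result that we know is due to Ducatez \cite{Duc17}. If the masses are equal and the friction is sent to zero \emph{before} $N\to\infty$, the temperature becomes an explicit sum over normal modes,
\begin{equation}\label{eq:weak}
\sum_j\phi_j(x)^2\,\frac{T_L\phi_j(1)^2+T_R\phi_j(N)^2}{\phi_j(1)^2+\phi_j(N)^2}.
\end{equation}
For disorder with a density, Ducatez showed that the expectation of \eqref{eq:weak} converges on the scale $\sqrt N$ to a mixture of error functions.

In this article we prove all three predictions for the actual steady state, at any fixed friction and with no regularity assumption on the disorder. We also describe the step in a single sample. Each frequency switches from $T_L$ to $T_R$ at its own position, and these positions form a Gaussian process.

Our second contribution concerns dimensions $d\ge2$, where we know of no earlier theorem on the profile of a disordered harmonic crystal. At strong disorder we prove that the profile between two baths is a step. For a general domain with prescribed boundary temperature, we find the rule that replaces the Laplace equation.

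The starting point is the \emph{Wigner reduction} of Becker, Menegaki and Yu \cite{BM22,BMY23}. Friction acts only on the boundary, so the damped system can be expressed through boundary values of the undamped one. They use this to locate the eigenvalues of the generator. We use it on the real frequency axis to compare the responses to the different baths. In the ratio of two responses the resonant denominator cancels, so we never have to resolve resonances of exponentially small width. The other tools are credited where they are used.

Several questions remain. We do not expect our bound $N^{2/3+o(1)}$ on the width in $d\ge2$ to be sharp. We say nothing about weak disorder in $d\ge2$; for $d\ge3$ a recent preprint \cite{Ope26} establishes absolutely continuous spectrum there, and no step should be expected. The interacting spin chains that are also discussed in \cite{DDHS17} are outside our scope.

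\subsection{Disordered oscillators coupled to heat baths}
Let the masses and pinning constants $(m_x,\eta_x)_{x\in\ZZ^d}$ be iid pairs whose law has compact support in $(0,\infty)\times[0,\infty)$. On $\ell^2(\ZZ^d)$ set
\[
(Bq)_x=(2d+\eta_x)q_x-\sum_{y\sim x}q_y,\qquad \m=\operatorname{diag}(m_x),\qquad \cH=\m^{-1/2}B\m^{-1/2}.
\]
We write $B_D$ and $\cH_D$ for the restrictions to $D\subset\ZZ^d$. The density of states $\cN$ is the expected spectral measure of $\cH$ at the origin.

The oscillators occupy a finite set $\Lambda$ with fixed walls. Each site $a$ of a set $F\subset\Lambda$ is coupled to a bath at temperature $\tau_a>0$, with a friction $\gamma>0$ that does not depend on $\Lambda$:
\begin{equation}\label{eq:SDE}
\begin{split}
dq_x&=m_x^{-1}p_x\,dt,\\
dp_x&=-(B_\Lambda q)_x\,dt+1_{x\in F}\big(-\gamma m_x^{-1}p_x\,dt+\sqrt{2\gamma\tau_x}\,dW_x\big).
\end{split}
\end{equation}
The $W_x$ are independent Wiener processes. In all the geometries below there is a unique invariant measure $\langle\cdot\rangle$ for each realization of the disorder. We study the momentum covariance and the temperature
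\[
K(x,y)=\frac{\langle p_xp_y\rangle}{\sqrt{m_xm_y}},\qquad T_x=K(x,x).
\]
The symbols $\PP$, $\EE$ and $\Cov$ always refer to the disorder.

\subsection{The one-dimensional chain}
\begin{Assumption}\label{ass:chain}
We have $d=1$, $\Lambda=[N]:=\{1,\dots,N\}$, $F=\{1,N\}$, $\tau_1=T_L$ and $\tau_N=T_R\ne T_L$. The law of $(m_0,\eta_0)$ is not a point mass.
\end{Assumption}
At squared frequency $\lambda$ the transfer matrices are
\[
A_x(\lambda)=\begin{pmatrix}2+\eta_x-\lambda m_x&-1\\1&0\end{pmatrix},\qquad A_{a,b}=A_b\cdots A_{a+1}.
\]
There is at most one $\lambda$ for which $\eta_0-\lambda m_0$ is deterministic. Let $\cC$ consist of this value, if it exists, and of $0$. For $\lambda,\lambda'\in(0,\infty)\setminus\cC$ define
\begin{align*}
L(\lambda)&=\lim_{N\to\infty}N^{-1}\EE\log\|A_{0,N}(\lambda)\|,\\
\Sigma(\lambda,\lambda')&=\lim_{N\to\infty}N^{-1}\Cov\big(\log\|A_{0,N}(\lambda)\|,\log\|A_{0,N}(\lambda')\|\big).
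\end{align*}
We shall see that these limits exist, that $L$ and $\sigma(\lambda):=\Sigma(\lambda,\lambda)^{1/2}$ are positive, and that there is a continuous centred Gaussian process $Z$ with covariance $\Sigma$. For $u\in\RR$ put
\[
\Theta_u(\lambda)=\begin{cases}T_L,&u<Z(\lambda)/(2L(\lambda)),\\ T_R,&\text{otherwise.}\end{cases}
\]
The values on $\cC$ will not matter.

\subsection{Main results}
\begin{theo}[Step profile]\label{theo:step}
Under Assumption \ref{ass:chain}, almost surely
\[
\lim_{N\to\infty}\ \max_{(\log N)^7\le x\le N/2-\sqrt N(\log N)^3}\big(|T_x-T_L|+|T_{N-x}-T_R|\big)=0.
\]
\end{theo}

\begin{theo}[The front \& local equilibrium]\label{theo:front}
Under Assumption \ref{ass:chain}, let $x(u)=\lfloor N/2+u\sqrt N\rfloor$.
\begin{itemize}
\item[(i)] \emph{Local state:} Let $u_1,\dots,u_p$ be distinct, and let $\cH^1,\dots,\cH^p$ be independent copies of $\cH$, independent of $Z$. In the sense of finite-dimensional distributions,
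\[
\big(K(x(u_i)+y,x(u_i)+z)\big)_{i\le p;\,y,z\in\ZZ}\Longrightarrow\big(\Theta_{u_i}(\cH^i)(y,z)\big)_{i\le p;\,y,z\in\ZZ}.
\]
\item[(ii)] \emph{Profile:} Let $\mathsf T(u)=\int\Theta_u\,d\cN$. For $g\in L^1(\RR)$, the variable $\int g(u)T_{x(u)}\,du$ converges in law to $\int g(u)\mathsf T(u)\,du$. With $\Phi$ the standard normal distribution function,
\begin{equation}\label{eq:erf}
\lim_{N\to\infty}\EE T_{x(u)}=T_L+(T_R-T_L)\int\Phi\Big(\frac{2uL(\lambda)}{\sigma(\lambda)}\Big)\,\cN(d\lambda).
\end{equation}
\item[(iii)] \emph{No local equilibrium and no self-averaging:} For every $u$, the matrix $\Theta_u(\cH)$ is non-diagonal with positive probability. For every $u\neq0$, the variable $\mathsf T(u)$ is not almost surely constant.
\end{itemize}
\end{theo}

\begin{rem}
In a Gibbs state the momenta are independent, so (iii) rules out local equilibrium. Formula \eqref{eq:erf} shows that $\sqrt N$ is the exact width. It has the form found in \cite{Duc17} for vanishing friction; indeed, none of the limits depends on $\gamma$.
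\end{rem}

Next we consider crystals with strongly disordered pinning.
\begin{Assumption}\label{ass:crystal}
We have $d\ge2$, all masses equal $1$, and $\eta_0$ has a density $\rho$ with $\|\rho\|_\infty<1/(32d^2)$.
\end{Assumption}

\begin{theo}[Step profile in every dimension]\label{theo:slab}
Under Assumption \ref{ass:crystal}, let $\Lambda=[N]\times[N_2]\times\dots\times[N_d]$ with $N_i\le N$. Let $F$ consist of the faces $\{x_1=1\}$ and $\{x_1=N\}$, at temperatures $T_L$ and $T_R$. Then for every $k$,
\[
\EE\max\big\{|T_x-T_L|:\ x_1\le N/2-N^{2/3}(\log N)^{10}\big\}=\mathcal O(N^{-k}),
\]
and the mirror statement holds for $T_R$.
\end{theo}

Now let $\Omega\subset\RR^d$ be a bounded open set equal to the interior of its closure, and let $\tau:\overline\Omega\to(0,\infty)$ be bounded. Take $\Lambda=N\Omega\cap\ZZ^d$, let $F$ be the set of its sites with a neighbour outside $\Lambda$, and put $\tau_a=\tau(a/N)$.

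\begin{theo}[Nearest-bath rule]\label{theo:domain}
Under Assumption \ref{ass:crystal} there are norms $\|\cdot\|_\lambda$ on $\RR^d$, $\lambda>0$, which depend only on $d$ and $\rho$, have the symmetries of the lattice, and satisfy the following. Let $\xi\in\Omega$, and let $\Pi_\lambda(\xi)$ be the set of points of $\partial\Omega$ nearest to $\xi$ in $\|\cdot\|_\lambda$. Suppose that, for almost every $\lambda$, the function $\tau$ is continuous at each point of $\Pi_\lambda(\xi)$ and takes a single value $\tau_\xi(\lambda)$ there. Then for $x=\lfloor N\xi\rfloor$,
\[
\EE\big|T_x-\tau_\xi(B)(x,x)\big|\to0,\qquad\text{and so}\qquad \EE T_x\to\int\tau_\xi\,d\cN .
\]
\end{theo}

\begin{rem}
The hypothesis holds for almost every $\xi$ if $\Omega$ is strictly convex and $\tau$ is continuous, and also for a cube with one temperature on each face; see Examples \ref{ex:convex} and \ref{ex:cube}. The smallness of $\|\rho\|_\infty$ is used only to obtain the localization bound \eqref{eq:AM}.
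\end{rem}

\smallskip\noindent\textbf{Notation.}
Constants $C,c>0$ do not depend on $N$, and $f\asymp g$ means $cg\le f\le Cg$. We write $e_x$ for the unit vector at the site $x$, and $|x|$ for the maximum norm of a site or of a point of $\Omega$. Transfer matrices carry the Hilbert--Schmidt norm, and the vectors they act on carry the Euclidean norm. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $\mathcal O(N^{-k})$ for every $k$, uniformly in the sites and frequencies under consideration. Polynomially many such events may be intersected. Throughout, $N$ is large and $\kappa=\lceil(\log N)^2\rceil$.

\section{The steady state and the Wigner reduction}
\subsection{The invariant measure and its covariance}
In all our geometries $F$ contains every $x\in\Lambda$ whose left neighbour $x-(1,0,\dots,0)$ is outside $\Lambda$. An eigenvalue $z$ of the drift in \eqref{eq:SDE} gives a vector $q\ne0$ with
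\[
(B_\Lambda+z^2\m+z\gamma1_F)q=0.
\]
Let $x$ be a site with $q_x\neq0$ and smallest first coordinate. If its left neighbour were in $\Lambda$, the equation at that neighbour would give $q_x=0$. Hence $x\in F$. Taking the inner product with $q$, we see that $z$ solves a quadratic equation with positive coefficients, so $\operatorname{Re}z<0$.

Thus \eqref{eq:SDE} is a stable Ornstein--Uhlenbeck process with a unique invariant measure, which is centred Gaussian. Also, the complex symmetric matrix
\[
G(\lambda)=(B_\Lambda-\lambda\m-i\gamma\sqrt\lambda\,1_F)^{-1}
\]
exists for all $\lambda\ge0$. It is the response of $q$ to a force of frequency $\sqrt\lambda$. The noises are independent and white with intensities $2\gamma\tau_a$, so Plancherel's theorem gives the classical formula (see \cite{CL71,Dha08})
\begin{equation}\label{eq:K}
K=\sum_{a\in F}\tau_aK_a,\qquad
\langle\phi,K_a\phi\rangle=\frac\gamma\pi\int_0^\infty\sqrt\lambda\,\big|\langle\m^{1/2}\phi,G(\lambda)e_a\rangle\big|^2\,d\lambda
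\end{equation}
for real $\phi$. When all $\tau_a$ equal $1$, the Gibbs measure is invariant. Therefore
\begin{equation}\label{eq:sumrule}
0\le K_a\le I,\qquad\sum_{a\in F}K_a=I.
\end{equation}

\subsection{Reduction to the undamped system}
Let $R_D=(B_D-\lambda\m)^{-1}$ be the undamped resolvent, extended by zero outside $D$.

\begin{prop}[Wigner reduction]\label{prop:Wigner}
\emph{(i)} Suppose that $R_\Lambda$ exists, and let $W_F=R_\Lambda|_{F\times F}$ be the Wigner matrix. For $x\in\Lambda$, the vectors $g=(Ge_x)|_F$ and $g^0=(R_\Lambda e_x)|_F$ satisfy
\[
g^0=(I-i\gamma\sqrt\lambda\,W_F)\,g,\qquad g=(I+i\gamma\sqrt\lambda\,G|_{F\times F})\,g^0 .
\]
\emph{(ii)} For the chain, $1\le x<N$ and $\lambda$ in a compact subset of $(0,\infty)$,
\begin{align*}
|G(x,N)|+|G(x+1,N)|&\asymp|G(1,N)|\,\|A_{0,x}\|,\\
|G(x,1)|+|G(x+1,1)|&\asymp|G(1,N)|\,\|A_{x,N}\|.
\end{align*}
\end{prop}
\begin{proof}
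For (i), apply $G-R_\Lambda=i\gamma\sqrt\lambda R_\Lambda1_FG=i\gamma\sqrt\lambda\,G1_FR_\Lambda$ to $e_x$ and restrict to $F$.

For (ii), let $f=Ge_N$ and put $f(0)=i\gamma\sqrt\lambda f(1)$. This absorbs the rank one friction term, and $f$ solves the undamped equation at the sites $1,\dots,N-1$. Hence
\[
(f(x+1),f(x))^T=G(1,N)\,A_{0,x}(1,i\gamma\sqrt\lambda)^T .
\]
For a real matrix $A$ and real $t$ we have $|A(1,it)^T|^2=|A(1,0)^T|^2+t^2|A(0,1)^T|^2$. This gives the first estimate. The second follows in the same way from the other end, using $G(N,1)=G(1,N)$ and $\|A^{-1}\|=\|A\|$.
\end{proof}

\section{The disordered chain}
By Proposition \ref{prop:Wigner}(ii), a mode located near $x$ should belong to the bath on the side where the transfer matrix is smaller. We have to compare the two sides at the frequency of the mode, which is itself random.

In this section Assumption \ref{ass:chain} holds. We fix a finite union $J$ of compact intervals in $(0,\infty)\setminus\cC$, on which the constants may depend, and we set
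\[
n=\kappa^3,\qquad\delta=e^{-(\log N)^3}.
\]

\subsection{Products of transfer matrices}
For $k\ge1$ and a unit vector $v\in\RR^2$ let
\[
X_y^{k,v}(\lambda)=\log\frac{|A_{y-k,y}v|}{|A_{y-k,y-1}v|},\qquad X^k_y=X_y^{k,(1,0)},\qquad S_{a,b}=\sum_{a<y\le b}X_y^\kappa.
\]
The variable $X_y^{k,v}$ is bounded by a constant and depends only on the sites in $(y-k,y]$. By telescoping,
\begin{equation}\label{eq:telescope}
\log|A_{a,b}v|=\sum_{a<y\le b}X_y^{y-a,v}.
\end{equation}

A matrix $A$ of determinant one maps unit vectors $v,w$ to directions whose angle has sine at most $1/(|Av||Aw|)$. Hence $|X_y^{k,v}-X_y^{k,w}|\le C\min(1,1/(|Av||Aw|))$ with $A=A_{y-k,y-1}$. For $k'\ge k$ we have $X_y^{k',v'}=X_y^{k,w}$, where $w$ is independent of the sites in $(y-k,y]$. Lemma \ref{lemm:Furst} therefore gives
\begin{equation}\label{eq:forget}
\EE|X_y^{k',v'}(\lambda)-X_y^{k,v}(\lambda)|\le Ce^{-ck}\qquad(k'\ge k,\ \lambda\in J).
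\end{equation}

So $X_y^{k,v}$ converges exponentially fast in $L^2$ to a bounded stationary sequence $X_y$ that does not depend on $v$. Since $X_0$ is independent of $X_y^y$ for $y\geq1$, the covariances of this sequence decay exponentially. By \eqref{eq:telescope}, $\log\|A_{0,N}\|-\sum_{y\in[N]}X_y$ is bounded in $L^2$. Thus
\[
L(\lambda)=\EE X_0(\lambda),\qquad\Sigma(\lambda,\lambda')=\sum_{y\in\ZZ}\Cov(X_0(\lambda),X_y(\lambda')).
\]
The function $X_y^k$ is Lipschitz in $\lambda$ with constant $C^k$. Together with \eqref{eq:forget}, this shows that $L$ and $\Sigma$ are H\"older continuous on $J$ and $J^2$. By Kolmogorov's criterion $Z$ has a continuous version. We put $L_0=\min_JL>0$.

\begin{lemm}[Central limit theorem]\label{lemm:CLT}
For each $N$ let $(\epsilon_y)_{y\in[N]}$ take values in $\{0,\pm1\}$, with $\mathcal O(1)$ changes of value and $o(N)$ zeros. Put
\[
Z_N(\lambda)=N^{-1/2}\sum_{y\in[N]}\epsilon_y\big(X_y^\kappa(\lambda)-\EE X_y^\kappa(\lambda)\big).
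\]
If $\lambda_i^N\to\lambda_i$ in $J$ for $i\le k$, then $(Z_N(\lambda_i^N))_{i\le k}$ converges in law to $(Z(\lambda_i))_{i\le k}$.
\end{lemm}
\begin{proof}
Replacing $X^\kappa_y$ by $X_y$ changes $Z_N$ by $o(1)$ in $L^2$. So the covariance of $Z_N$ converges to $\Sigma$ uniformly. Cut $[N]$ into blocks of length $\lfloor N^{1/4}\rfloor$ separated by gaps of length $\kappa$. The gaps contribute a variance $\mathcal O(\kappa^2N^{-1/4})$. The contributions of the blocks are independent and each is $\mathcal O(N^{-1/4})$. Lindeberg's theorem applies.
\end{proof}

\begin{lemm}[Stability in the frequency]\label{lemm:add}
Let $\lambda\in J$. W.o.p., for all $0\le a\le b\le N$ and all $|\lambda'-\lambda|\le\delta$,
\[
\big|\log\|A_{a,b}(\lambda')\|-S_{a,b}(\lambda)\big|\le C\kappa,\qquad|S_{a,b}(\lambda)-(b-a)L(\lambda)|\le C\kappa\sqrt{b-a}.
\]
\end{lemm}
\begin{proof}
By \eqref{eq:forget} and Markov's inequality, w.o.p. $|X_y^{k,v}-X_y^\kappa|\le1/N$ for $y\in[N]$, $\kappa\le k\le N$ and both coordinate vectors $v$. With \eqref{eq:telescope} this gives the first bound for $\lambda'=\lambda$, with some constant $C_0$.

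Now expand $A_{a,b}(\lambda')$ in the differences $A_y(\lambda')-A_y(\lambda)$, which have norm at most $C\delta$. A term with $k$ differences contains $k+1$ unperturbed products. Its norm is therefore at most $e^{S_{a,b}+C_0\kappa}(C\delta e^{C_0\kappa})^k$. Summing over all terms,
\[
\|A_{a,b}(\lambda')-A_{a,b}(\lambda)\|\le e^{S_{a,b}+C_0\kappa}\big((1+C\delta e^{C_0\kappa})^N-1\big)\le\tfrac12\|A_{a,b}(\lambda)\|.
\]
This proves the first bound.

The second is trivial for $b-a<\kappa$. Otherwise split $S_{a,b}$ into the $\kappa$ residue classes of $y$ modulo $\kappa$. Each is a sum of independent bounded variables. By Hoeffding's inequality it is within $\sqrt{b-a}$ of its mean, except with probability $2e^{-c\kappa}$. Finally $|\EE X_y^\kappa-L|\le Ce^{-c\kappa}$.
\end{proof}

We also need a form of localization. Such results for singular disorder go back to \cite{CKM87}. The short proof below uses the fact that the bad frequencies are given by a polynomial inequality, an idea that appears in \cite{JZ19}. For $n\le y\le N-n$ define
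\[
\cB_y=\big\{\lambda\in J:\ \|A_{y-n,y+n}\|^2\le e^{L_0n}\big(\|A_{y-n,y}\|^2+\|A_{y,y+n}\|^2\big)\big\}.
\]

\begin{lemm}[No double resonances]\label{lemm:loc}
\emph{(i)} W.o.p., $\cB_y\cap\cB_{y'}=\emptyset$ whenever $|y-y'|\ge2n$.

\emph{(ii)} If $\lambda\in J\setminus\cB_y$ and a real $f$ solves $(B-\lambda\m)f=0$ on $(y-n,y+n]$, then
\[
|f(y)|+|f(y+1)|\le Ce^{-L_0n/2}\|f\|_\infty .
\]
\end{lemm}
\begin{proof}
(i) Since $\kappa\sqrt n=o(n)$, Lemma \ref{lemm:add} shows that a fixed $\lambda\in J$ lies outside $\cB_y$ w.o.p. The set $\cB_y$ is defined by a polynomial inequality of degree at most $4n$, so it is a union of at most $Cn$ closed intervals. If $\cB_y$ meets $\cB_{y'}$, then an endpoint of one of these sets lies in the other. The two sets are independent. Condition on either one and take a union bound over its endpoints.

(ii) Write $A_-=A_{y-n,y}$ and $A_+=A_{y,y+n}$. For a unit vector $w$, insert $I=ww^T+w^\perp(w^\perp)^T$ between them. Since $|A_-^Tw^\perp|=|A_-^{-1}w|$, we get
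\[
\|A_+A_-\|\le|A_+w|\,\|A_-\|+\|A_+\|\,|A_-^{-1}w|.
\]
Take $w$ parallel to $(f(y+1),f(y))^T$. The images of this vector under $A_+$ and $A_-^{-1}$ have norm at most $2\|f\|_\infty$, and the claim follows.
\end{proof}

\subsection{The temperature of a localized mode}
For $7n\le x\le N-7n$ let $I_x=[x-5n,x+5n]$. Let $(\lambda_j,\phi_j)$ be a real orthonormal eigensystem of $\cH_{I_x}$, and let $\nu_x$ be the probability measure with mass $\phi_j(x)^2$ at $\lambda_j$. Let $\chi_x$ be the indicator function of $(x-3n,x+3n]$. Set $\vartheta(t)=T_L$ for $t>0$ and $\vartheta(t)=T_R$ for $t\le0$. Finally put
\[
\cS_x=S_{x,N}-S_{0,x},\qquad\mathcal E_x=(\RR\setminus J)\cup\{\lambda\in J:|\cS_x(\lambda)|\le n^2\}.
\]

\begin{prop}\label{prop:modes}
W.o.p., for all $x\in[7n,N-7n]$,
\begin{equation}\label{eq:modes}
\Big\|Ke_x-\chi_x\sum_{\lambda_j\in J}\vartheta(\cS_x(\lambda_j))\,\phi_j(x)\phi_j\Big\|\le2\max(T_L,T_R)\,\nu_x(\mathcal E_x)^{1/2}+\frac1N .
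\end{equation}
Moreover, for all $\lambda_j\in J$ and $0\le a\le b\le N$,
\begin{equation}\label{eq:Sj}
|S_{a,b}(\lambda_j)-(b-a)L(\lambda_j)|\le C\kappa\sqrt{b-a}+Cn .
\end{equation}
\end{prop}
\begin{proof}
\emph{Step 1 - Random frequencies}: For intervals contained in $(0,x-6n]$ or in $(x+6n,N]$, the conclusions of Lemma \ref{lemm:add} involve only sites outside $I_x$. By conditioning on $I_x$, they hold w.o.p. at every $\lambda_j\in J$. The remaining sites change each sum $S_{a,b}$ by $\mathcal O(n)$. They also change $\log\|A_{0,x}\|$ and $\log\|A_{x,N}\|$ by $\mathcal O(n)$, since they lie at one end of these products. This proves \eqref{eq:Sj}, and shows that
\begin{equation}\label{eq:ratio}
\log\frac{\|A_{x,N}(\lambda)\|}{\|A_{0,x}(\lambda)\|}=\cS_x(\lambda_j)+\mathcal O(n)\qquad\text{for }|\lambda-\lambda_j|\le\delta .
\end{equation}
From now on we assume this and the event of Lemma \ref{lemm:loc}(i).

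\emph{Step 2 - Quasimodes}: Let $\lambda_j\notin\mathcal E_x$. If $\lambda_j\notin\cB_x$, then $|\phi_j(x)|\le\delta$ by Lemma \ref{lemm:loc}(ii). Otherwise $\lambda_j\notin\cB_{x\pm3n}$. In that case put
\[
f=\m^{-1/2}\chi_x\phi_j,\qquad h=(B-\lambda_j\m)f .
\]
The vector $h$ involves only the values of $\phi_j$ at $x\pm3n$ and $x\pm3n+1$. Hence $\|h\|\le Ce^{-L_0n/2}\le\delta^2$.

\emph{Step 3 - A quasimode sees one bath}: In the second case we claim that
\begin{equation}\label{eq:onebath}
\|K\chi_x\phi_j-\vartheta(\cS_x(\lambda_j))\chi_x\phi_j\|\le C\delta .
\end{equation}
We treat $\cS_x(\lambda_j)>n^2$; for the other sign, exchange the two ends. We estimate the integral \eqref{eq:K} for $\langle\chi_x\phi_j,K_N\chi_x\phi_j\rangle$.

Since $f$ vanishes on $F$, we have $\langle(B-\lambda\m)f,Ge_N\rangle=f(N)=0$. That is,
\[
(\lambda-\lambda_j)\langle\m f,G(\lambda)e_N\rangle=\langle h,G(\lambda)e_N\rangle .
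\]
By \eqref{eq:sumrule}, the region $|\lambda-\lambda_j|>\delta$ thus contributes at most
\[
\delta^{-2}\langle\m^{-1/2}h,K_N\m^{-1/2}h\rangle\le C\delta^2.
\]
For $|\lambda-\lambda_j|\le\delta$, we have $\|A_{0,y}\|\le e^{Cn}\|A_{0,x}\|$ on the support of $f$. Proposition \ref{prop:Wigner}(ii) and \eqref{eq:ratio} then give
\[
|\langle\m f,Ge_N\rangle|^2\le e^{Cn-2n^2}\big(|G(x,1)|^2+|G(x+1,1)|^2\big).
\]
So this region contributes at most $e^{Cn-2n^2}(K_1(x,x)+K_1(x+1,x+1))\le\delta^2$. Since $K_N^2\le K_N$ and $K-T_LI=(T_R-T_L)K_N$, we obtain \eqref{eq:onebath}.

\emph{Step 4 - Summation}: Write $e_x=\sum_j\phi_j(x)\chi_x\phi_j$. By Steps 2 and 3, the terms with $\lambda_j\notin\mathcal E_x$ contribute at most $Cn\delta\le1/N$ to \eqref{eq:modes}. The other terms are bounded using orthonormality and $\|K\|\le\max(T_L,T_R)$.
\end{proof}

\subsection{The step profile}
\begin{proof}[Proof of Theorem \ref{theo:step}]
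We first note that no point of $\cC$ is an eigenvalue of $\cH$, for any configuration with values in the support of the disorder. Indeed, $\langle f,Bf\rangle=0$ forces $f$ to be constant. At the other point of $\cC$, the operator $B-\lambda\m$ has constant coefficients. In particular $\cN(\cC)=0$.

Let $\bar\lambda$ be a deterministic bound on $\|\cH\|$, and take
\[
J=J_\varepsilon=\{\lambda\in[0,\bar\lambda]:\dist(\lambda,\cC)\ge\varepsilon\}.
\]
Then
\begin{equation}\label{eq:critical}
\lim_{\varepsilon\to0}\ \limsup_{N\to\infty}\ \sup\nu_x(\RR\setminus J_\varepsilon)=0,
\end{equation}
where the supremum is over $x$ and all such configurations. If this failed, we could translate $x$ to the origin and pass to a pointwise limit of configurations. The spectral measures would converge weakly, since their moments do. The limit would have an atom in $\cC$, which we have excluded.

For $x\le N/2-\sqrt N(\log N)^3$ and $\lambda_j\in J$, estimate \eqref{eq:Sj} gives
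\[
\cS_x(\lambda_j)\ge(N-2x)L_0-C\kappa\sqrt N>n^2.
\]
By \eqref{eq:modes}, w.o.p.
\[
|T_x-T_L|\le3\max(T_L,T_R)\,\nu_x(\RR\setminus J_\varepsilon)^{1/2}+1/N
\]
for all $x$ in the stated range. The right half is treated in the same way. Apply the Borel--Cantelli lemma, and then let $\varepsilon\to0$ along a sequence in \eqref{eq:critical}.
\end{proof}

\subsection{Scaling limit of the front}
\begin{proof}[Proof of Theorem \ref{theo:front}]
\emph{Step 1 - Separating the near and far disorder}: Fix finitely many triples $(i,y,z)$. For each of them take $x=x(u_i)+z$, and let $\nu_N^{i,y,z}$ be the signed measure with mass $\phi_j(x(u_i)+y)\phi_j(x)$ at $\lambda_j$. Define $Z_N$ as in Lemma \ref{lemm:CLT}, with $\epsilon_s=0$ if $|s-x(u_i)|\le7n$ for some $i$, and $\epsilon_s=\operatorname{sgn}(s-N/2)$ otherwise. Then $Z_N$ is independent of all these measures.

Put $Y_N^i=Z_N-2u_iL$ and $Y^i=Z-2u_iL$, so that $\Theta_{u_i}=\vartheta(Y^i)$. Applying \eqref{eq:Sj} to the interval between $x$ and $N/2$, we find that w.o.p.
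\begin{equation}\label{eq:SY}
\cS_x(\lambda_j)=\sqrt N\,Y_N^i(\lambda_j)+\mathcal O(N^{1/3})\qquad(\lambda_j\in J).
\end{equation}

The neighbourhoods of the sites $x(u_i)$ are disjoint. We may therefore realize the disorder in the $i$-th one as a translate of the disorder of $\cH^i$. Then $\nu_N^{i,y,z}$ has total variation at most $1$ and converges weakly to the measure $\nu^{i,y,z}$ defined by $\int g\,d\nu^{i,y,z}=g(\cH^i)(y,z)$.

\emph{Step 2 - Smoothed observables}: Let $\varphi:\RR\to[0,1]$ be continuous and supported in $J$. Let $\vartheta_\varepsilon$ be continuous, monotone and equal to $\vartheta$ outside $(-\varepsilon,\varepsilon)$. We claim that, jointly in the triples,
\begin{equation}\label{eq:smooth}
\int\varphi\,\vartheta_\varepsilon(Y^i_N)\,d\nu_N^{i,y,z}\Longrightarrow\int\varphi\,\vartheta_\varepsilon(Y^i)\,d\nu^{i,y,z}.
\end{equation}
These variables are bounded, so it suffices to consider mixed moments. Given the $\cH^i$, a moment of order $k$ is the integral of
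\[
\EE\prod_{l\le k}\varphi(\lambda_l)\,\vartheta_\varepsilon(Y_N^{i_l}(\lambda_l))
\]
against a product of $k$ of the measures. By Lemma \ref{lemm:CLT}, this function of $(\lambda_1,\dots,\lambda_k)$ converges uniformly to its counterpart for $Z$, which is continuous. This proves \eqref{eq:smooth}.

\emph{Step 3 - Removing the smoothing}: Let $g_\varepsilon$ be continuous with $1_{[-\varepsilon,\varepsilon]}\le g_\varepsilon\le1_{[-2\varepsilon,2\varepsilon]}$. By \eqref{eq:modes}, \eqref{eq:SY} and the Cauchy--Schwarz inequality, w.o.p.
\[
\Big|K(x(u_i)+y,x)-\int\varphi\,\vartheta_\varepsilon(Y_N^i)\,d\nu_N^{i,y,z}\Big|^2\le C'\int\big(1-\varphi+\varphi g_\varepsilon(Y^i_N)\big)\,d\nu_N^{i,z,z}+\frac{C'}{N},
\]
where $C'$ depends only on $T_L$ and $T_R$. The same inequality holds for $\Theta_{u_i}(\cH^i)(y,z)$, with $Y^i$ and the limiting measures.

By Lemma \ref{lemm:nondeg}, $\min_J\sigma>0$. So in both cases the expectation of the right-hand side has upper limit at most $C'\int(1-\varphi)\,d\cN+C\varepsilon$. Let $\varepsilon\to0$, and then let $J$ and $\varphi$ increase, using $\cN(\cC)=0$. This proves (i).

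\emph{Step 4 - The profile}: By (i), $\EE\prod_iT_{x(u_i)}\to\EE\prod_i\mathsf T(u_i)$ for distinct $u_i$. By dominated convergence, all moments of the bounded variable $\int g(u)T_{x(u)}\,du$ converge to those of $\int g\mathsf T$. The case $p=1$ gives \eqref{eq:erf}.

\emph{Step 5 - Proof of (iii)}: The almost sure spectrum of $\cH$ is the support of $\cN$. It is infinite, because the vectors $\cH^ke_0$ are linearly independent. By Lemma \ref{lemm:nondeg} it contains points $\lambda,\lambda'\notin\cC$ for which $(Z(\lambda),Z(\lambda'))$ is non-degenerate. With positive probability, $Z-2uL$ is then positive near $\lambda$ and negative near $\lambda'$. On this event $\Theta_u(\cH)$ is almost surely not a multiple of the identity. It is then not diagonal, since a diagonal matrix that commutes with $\cH$ is such a multiple.

Let $u>0$; the case $u<0$ is symmetric. A centred Gaussian measure on $C(J)$ gives positive mass to every ball about $0$. So with positive probability $Z<2uL$ on $J$, and then $|\mathsf T(u)-T_R|\le|T_L-T_R|\,\cN(\RR\setminus J)$. If $\mathsf T(u)$ were constant, it would therefore equal $T_R$. This contradicts \eqref{eq:erf}.
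\end{proof}

\section{Crystals in higher dimension}
From now on Assumption \ref{ass:crystal} holds. There are no useful transfer matrices, and we work instead with
\[
\ell_D(x,y)=-\log|R_D(x,y)|,\qquad\ell_D(x,Y)=\min_{y\in Y}\ell_D(x,y).
\]
We show that $\ell_D$ behaves like a first-passage metric. Constants are uniform for $\lambda$ in a bounded set.

\subsection{Reduction to a fixed frequency}
Let $D$ be finite and let $\Gamma$ be a deterministic real diagonal matrix. The inverse $\mathcal G_D=(B_D-\lambda-i\Gamma)^{-1}$ exists almost surely. We recall the argument of Aizenman and Molchanov \cite{AM93}, which is unaffected by $\Gamma$. We have $\mathcal G_D(x,x)=(\eta_x-\zeta)^{-1}$ with $\zeta$ independent of $\eta_x$, and
\[
\mathcal G_D(x,y)=\mathcal G_D(x,x)\sum_{x'\sim x}\mathcal G_{D\setminus\{x\}}(x',y)\qquad(y\ne x).
\]
Moreover $\int\rho(v)|v-\zeta|^{-1/2}dv\le(8\|\rho\|_\infty)^{1/2}<1/(2d)$. Induction on $|D|$ gives a constant $c_0>0$ with
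\begin{equation}\label{eq:AM}
\EE|\mathcal G_D(x,y)|^{1/2}\le e^{-c_0|x-y|/2},\quad\text{so w.o.p.}\quad|\mathcal G_D(x,y)|\le e^{\kappa-c_0|x-y|}.
\end{equation}
This applies to both $G$ and $R_D$. For $x\in D'\subset D$ we also have the resolvent identity
\begin{equation}\label{eq:GRI}
R_D(x,y)=R_{D'}(x,y)+\sum_{b\in D',\ b'\in D\setminus D',\ b\sim b'}R_{D'}(x,b)R_D(b',y).
\end{equation}
By \eqref{eq:AM}, \eqref{eq:GRI} and the Borel--Cantelli lemma, $R_{[-k,k]^d}(x,y)$ converges almost surely as $k\to\infty$. We call the limit $R_{\ZZ^d}(x,y)$. It satisfies \eqref{eq:AM}, and \eqref{eq:GRI} for finite $D'$, and its law has the symmetries of the lattice.

By \eqref{eq:K} and the identity $\Imag G(x,x)=\gamma\sqrt\lambda\sum_{a\in F}|G(x,a)|^2$, we can write $K_a(x,x)=\int P_x(\lambda,a)\,\mu_x(d\lambda)$, where
\[
\mu_x(d\lambda)=\frac1\pi\Imag G(x,x)\,d\lambda,\qquad P_x(\lambda,a)=\frac{|G(x,a)|^2}{\sum_{b\in F}|G(x,b)|^2}.
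\]
Here $\mu_x$ is a probability measure on $(0,\infty)$. If the denominator vanishes, we take $P_x(\lambda,\cdot)$ uniform.

A change of $\eta_x$ is a rank one perturbation and multiplies $Ge_x$ by a scalar. So $P_x$ does not depend on $\eta_x$. Integrating $\Imag(\eta_x-\zeta)^{-1}$ over $\eta_x$, as in the spectral averaging of \cite{SW86}, gives
\begin{equation}\label{eq:average}
\EE\int\Psi\,d\mu_x\le\|\rho\|_\infty\int_0^\infty\EE\Psi(\lambda)\,d\lambda
\end{equation}
for every random function $\Psi\ge0$ that does not depend on $\eta_x$.

High frequencies are negligible. Let $\lambda_*=8d+2\|\eta_0\|_\infty$. For $\lambda\ge\lambda_*$, the Neumann series in the off-diagonal part gives $|G(x,a)|\le4\lambda^{-1}2^{-|x-a|}$. Hence
\begin{equation}\label{eq:tail}
\int_{\lambda_*}^\infty P_x(\lambda,a)\,\mu_x(d\lambda)\le C4^{-|x-a|}.
\end{equation}
For $\lambda\le\lambda_*$, insert \eqref{eq:AM} into both identities of Proposition \ref{prop:Wigner}(i). The first bounds $\max_F|g|$ from below, and the second bounds $|g(a)|$ from above. We obtain that w.o.p.
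\begin{equation}\label{eq:branch}
P_x(\lambda,a)^{1/2}\le e^{C\kappa}\max_{b\in F}\exp\big(\ell_\Lambda(x,F)-\ell_\Lambda(x,b)-c_0|a-b|\big).
\end{equation}
The right-hand side involves only the undamped crystal at one frequency.

\subsection{Concentration of the undamped resolvent}
\begin{lemm}\label{lemm:triangle}
Let $D$ be finite or $D=\ZZ^d$. For $x,y,z\in D$ and $t\ge0$,
\begin{align}
\PP\big(\ell_D(x,y)>\ell_D(x,z)+\ell_D(z,y)+t\big)&\le Ce^{-t},\label{eq:triangle}\\
\PP\big(\ell_D(x,y)>t\big)&\le Ce^{-ct}\quad\text{if }x=y\text{ or }x\sim y.\label{eq:edge}
\end{align}
\end{lemm}
\begin{proof}
By Fatou's lemma it suffices to treat finite $D$. The Schur complement formula at $z$ reads
\begin{equation}\label{eq:schur}
R_D(x,y)=R_{D\setminus\{z\}}(x,y)+\frac{\psi(x)\psi(y)}{w},\qquad w=\eta_z-\zeta,
\end{equation}
where $\psi$ and $\zeta$ do not depend on $\eta_z$, and $\psi(z)=1$.

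If $\psi(x)\psi(y)=0$, the event in \eqref{eq:triangle} does not occur. Otherwise
\[
\frac{R_D(x,y)}{R_D(x,z)R_D(z,y)}=w(1+\beta w)
\]
with $\beta$ independent of $\eta_z$. If $\beta\neq0$, the root of this polynomial that is farther from $w$ is at distance at least $1/(2|\beta|)$. So in all cases $|w(1+\beta w)|$ is at least half the distance from $w$ to the nearest root. It is less than $e^{-t}$ only on a set of measure at most $8e^{-t}$. This proves \eqref{eq:triangle}.

The case $x=y$ of \eqref{eq:edge} follows from \eqref{eq:AM} and
\[
R_D(x,x)^{-1}=2d+\eta_x-\lambda-\sum_{b,b'\sim x}R_{D\setminus\{x\}}(b,b').
\]
Now let $x\sim y$ and $z\ne x,y$. If $R_{D\setminus\{z\}}(x,y)\ne0$, then \eqref{eq:schur} can be written as
\[
R_D(x,y)=R_{D\setminus\{z\}}(x,y)\,(\eta_z-\zeta')\,R_D(z,z)
\]
with $\zeta'$ independent of $\eta_z$. Hence $\PP(\ell_D(x,y)>\ell_{D\setminus\{z\}}(x,y)+t)\le Ce^{-ct}$. Remove, one at a time, all neighbours of $x$ other than $y$. In the remaining set $D'$ we have $R_{D'}(x,y)=R_{D'}(x,x)R_{D'\setminus\{x\}}(y,y)$, and the diagonal case applies.
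\end{proof}

If $D$ is a box or $\ZZ^d$, we can add these estimates along a lattice path. Together with \eqref{eq:AM} this gives
\begin{equation}\label{eq:L2}
\EE\,\ell_D(x,y)^2\le C(1+|x-y|)^2.
\end{equation}

We use the following form of Talagrand's convex distance inequality \cite{Tal95}. Let $\cT$ be a function of independent variables $\omega_i$. Suppose that for each $\omega$ there are $\alpha_i\ge0$ with $\sum\alpha_i^2\le v$ such that $\cT(\omega')\le\cT(\omega)+\sum_i\alpha_i1_{\omega_i\ne\omega'_i}$ for all $\omega'$. Then $\cT$ differs from its median by at least $t$ with probability at most $4e^{-t^2/(4v)}$. Its application below follows the treatment of first-passage percolation in \cite{Kes93,Tal95}.

\begin{prop}[Concentration]\label{prop:conc}
Let $D$ be a box of diameter at most $2N^2$, or $D=\ZZ^d$. If $x,y\in D$ and $|x-y|\le CN$, then w.o.p.
\[
|\ell_D(x,y)-\EE\,\ell_D(x,y)|\le w_N:=N^{2/3}(\log N)^9 .
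\]
\end{prop}
\begin{proof}
Let $D$ first be a box. Write $\ell=\ell_D$, $r=\lfloor N^{1/3}\rfloor$ and $D_z=\{b\in D:|b-z|\le\kappa^2r\}$.

\emph{Step 1 - A local passage time}: By \eqref{eq:AM} and Lemma \ref{lemm:triangle}, w.o.p. all $z,z',z''\in D$ satisfy
\begin{equation}\label{eq:good}
\begin{gathered}
c_0|z-z'|-\kappa\le\ell(z,z')\le C\kappa(1+|z-z'|),\\
\ell(z,z'')\le\ell(z,z')+\ell(z',z'')+\kappa,
\end{gathered}
\end{equation}
and the lower bound also holds for every $\ell_{D_z}$. Call this the good event. On it, \eqref{eq:GRI} gives $|R_D(z,z')-R_{D_z}(z,z')|\le e^{-c\kappa^2r}$ for $|z-z'|\le r+1$. Hence $|\ell(z,z')-\ell_{D_z}(z,z')|\le1$ for these pairs.

For such a pair let $t(z,z')$ be the point of $[c_0r/2,C_1\kappa r]$ nearest to $\ell_{D_z}(z,z')$. We choose $C_1$ so that the upper cutoff is inactive on the good event. Let $\cT$ be the minimum of $\sum_it(z_{i-1},z_i)$ over all chains $x=z_0,\dots,z_k=y$ in $D$ with $k\ge1$ and steps of length at most $r+1$. Comparison with a straight chain shows that $\cT\le C\kappa N$. So a minimizing chain has at most $C\kappa N/r$ steps.

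\emph{Step 2 - Comparison with $\ell$}: On the good event, \eqref{eq:good} applied along a minimizing chain gives $\ell(x,y)\le\cT+C\kappa^2N/r$.

For the converse, let $|z-y|>r+1$ and $Q=\{b\in D:|b-z|\le r\}$. The identity $1_QR_De_y=R_D[B_D,1_Q]R_De_y$ reads
\[
R_D(z,y)=\sum_{b\in Q,\ b'\in D\setminus Q,\ b\sim b'}\big(R_D(z,b)R_D(b',y)-R_D(z,b')R_D(b,y)\big).
\]
Take the largest product in this sum, and use \eqref{eq:good} to move the first factor across the edge $bb'$. We find a site $z'$ with $|z-z'|\in\{r,r+1\}$ and
\[
\ell(z,y)\ge t(z,z')+\ell(z',y)-C\kappa .
\]
Here we used that the lower cutoff is inactive for steps of this length.

Iterate from $z=x$. Each step lowers $\ell(\cdot,y)$ by at least $c_0r/4$. So after at most $C\kappa N/r$ steps we are within distance $r+1$ of $y$, and one more step costs at most $C_1\kappa r$. Altogether, on the good event,
\[
|\ell(x,y)-\cT|\le C\kappa^2N^{2/3}.
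\]

\emph{Step 3 - Concentration of $\cT$}: Partition $\ZZ^d$ into cubes $U$ of side $\kappa^2r$, and regard the disorder in each cube as one variable. For an arbitrary configuration fix a minimizing chain. Let $n_U$ be the number of its steps for which $D_{z_{i-1}}$ meets $U$. Then $\sum_Un_U\le C\kappa N/r$.

The first and last of the starting points counted by $n_U$ are within distance $3\kappa^2r$. They can be joined at cost $C\kappa^3r$, so minimality gives $n_U\le C\kappa^3$. Using the same chain in another configuration shows that Talagrand's hypothesis holds with $\alpha_U=C_1\kappa r\,n_U$ and $v=C\kappa^6rN$. Hence $\cT$ is w.o.p. within $\kappa^4N^{2/3}$ of its median.

\emph{Step 4 - Conclusion}: We have shown that $\ell_D(x,y)$ is w.o.p. within $C\kappa^4N^{2/3}$ of a constant of size at most $C\kappa N$. The same follows for $\ZZ^d$. Indeed, if $D$ is the cube of radius $N^2$ about $x$, then \eqref{eq:AM}, \eqref{eq:GRI} and \eqref{eq:good} give $|\ell_{\ZZ^d}(x,y)-\ell_D(x,y)|\le1$ w.o.p. By \eqref{eq:L2} and the Cauchy--Schwarz inequality, the constant is within $C\kappa^4N^{2/3}$ of the mean.
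\end{proof}

\subsection{The step between two faces}
\begin{proof}[Proof of Theorem \ref{theo:slab}]
Denote the two faces by $F_L$ and $F_R$. Fix $\lambda\le\lambda_*$ and a site $x$ with $x_1\le N/2-w_N\log N$. Put $s=2x_1-1$ if $x_1\ge N^{3/4}$, and $s=\lfloor N/2\rfloor$ otherwise. Let
\[
D=\{y\in\Lambda:y_1\le s\},\qquad\ell^-=\ell_D(x,F_L),\qquad\ell^+=\ell_D(x,\{y\in D:y_1=s\}).
\]

We claim that $\ell^+\ge\ell^--2w_N$ w.o.p. In the first case, a reflection of $D$ fixes $x$ and exchanges its two ends. Mirror points have the same mean of $\ell_D(x,\cdot)$, so the claim follows from Proposition \ref{prop:conc}. In the second case, \eqref{eq:good} gives $\ell^-\le C\kappa N^{3/4}$ and $\ell^+\ge cN$.

In both cases $\min(s,N-s)\ge w_N\log N$. By \eqref{eq:AM} and \eqref{eq:GRI}, w.o.p. every $a\in F$ satisfies
\[
|R_\Lambda(x,a)-R_D(x,a)|\le e^{C\kappa-\ell^+-c_0w_N\log N}\le e^{-\ell^--w_N}.
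\]
Now $R_D(x,\cdot)$ vanishes on $F_R$, and its largest modulus on $F_L$ is $e^{-\ell^-}$. Hence $\ell_\Lambda(x,F_R)\ge\ell_\Lambda(x,F)+w_N-1$.

By \eqref{eq:branch}, w.o.p. $P_x(\lambda,a)\le e^{-w_N}$ for all $a\in F_R$. Since always $P_x\le1$, the bounds \eqref{eq:average} and \eqref{eq:tail} give $\EE\sum_{a\in F_R}K_a(x,x)=\mathcal O(N^{-k})$ for every $k$. Finally
\[
T_x-T_L=(T_R-T_L)\sum_{a\in F_R}K_a(x,x),
\]
and we sum over the at most $N^d$ sites $x$.
\end{proof}

\subsection{General domains}
\begin{proof}[Proof of Theorem \ref{theo:domain}]
\emph{Step 1 - The norms}: Fix $\lambda$ and let $h(y)=\EE\,\ell_{\ZZ^d}(0,y)$. By \eqref{eq:AM}, \eqref{eq:triangle} and \eqref{eq:L2},
\[
h(y+y')\le h(y)+h(y')+C,\qquad c_0|y|\le h(y)\le C(1+|y|).
\]
By Fekete's lemma, $\|y\|_\lambda=\lim_kh(ky)/k$ exists and extends to a norm on $\RR^d$. It has the lattice symmetries and is Borel in $\lambda$. This is the usual construction of a Lyapunov norm; compare \cite{Zer98} for energies below the spectrum. Since $h$ is Lipschitz, $h(y)=\|y\|_\lambda+o(|y|)$. Proposition \ref{prop:conc} now shows that w.o.p.
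\begin{equation}\label{eq:shape}
\ell_{\ZZ^d}(x,y)=\|x-y\|_\lambda+o(N)\qquad\text{for all }|y-x|\le CN,
\end{equation}
with a deterministic bound on the error.

\emph{Step 2 - Which baths are seen}: Let $\lambda\le\lambda_*$, and let $d_\lambda(\xi)$ be the distance from $\xi$ to $\partial\Omega$ in $\|\cdot\|_\lambda$. Every point of $\partial\Omega$ is a limit of points outside $\overline\Omega$. So there is a site $y\notin\Lambda$ with $\|x-y\|_\lambda\le Nd_\lambda(\xi)+o(N)$. Apply \eqref{eq:GRI} with $D'=\Lambda$ and $D=\ZZ^d$ to the pair $(x,y)$. By \eqref{eq:AM} and \eqref{eq:shape}, w.o.p.
\[
\ell_\Lambda(x,F)\le Nd_\lambda(\xi)+o(N).
\]
Next apply the same identity to the pair $(b,x)$ with $b\in F$. Both ends of an edge leaving $\Lambda$ are within distance $1$ of $N\partial\Omega$, so w.o.p.
\[
\ell_\Lambda(x,b)\ge\min_{\beta\in\partial\Omega}\big(N\|\xi-\beta\|_\lambda+c_0|b-N\beta|\big)-o(N).
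\]
Insert both bounds into \eqref{eq:branch}. W.o.p. we get $P_x(\lambda,a)^{1/2}\le e^{-N\mathcal I(a/N)+o(N)}$ for all $a\in F$, where
\[
\mathcal I(\alpha)=\min_{\beta\in\partial\Omega}\big(\|\xi-\beta\|_\lambda-d_\lambda(\xi)+c_0|\alpha-\beta|\big).
\]
This function is continuous, non-negative, and vanishes only on $\Pi_\lambda(\xi)$. By the hypothesis on $\tau$, for almost every $\lambda\le\lambda_*$ the sum $\sum_aP_x(\lambda,a)\tau_a$ tends to $\tau_\xi(\lambda)$ in $L^1(\PP)$. Put $\tilde\tau=\tau_\xi1_{(0,\lambda_*]}$. By \eqref{eq:average}, \eqref{eq:tail} and dominated convergence,
\[
\EE\Big|T_x-\int\tilde\tau\,d\mu_x\Big|\to0 .
\]

\emph{Step 3 - The spectral measure}: Let $\nu$ be the spectral measure of $B$ at $x$. It is supported in $[0,\lambda_*]$. The integral $\int\cos(t\sqrt\lambda)\,\mu_x(d\lambda)$ is the autocorrelation of $p_x$ in equilibrium at temperature $1$. So it is the $(p_x,p_x)$ entry of the exponential of $t$ times the drift matrix. The integral $\int\cos(t\sqrt\lambda)\,\nu(d\lambda)$ is the same entry for the infinite undamped crystal.

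The two drifts are uniformly bounded, and the two Taylor series in $t$ agree below order $\dist(x,F)$, which tends to infinity. By L\'evy's continuity theorem, $\int g\,d\mu_x-\int g\,d\nu\to0$ for every bounded continuous $g$, uniformly in the disorder. Both $\EE\mu_x$ and $\EE\nu=\cN$ have density at most $\|\rho\|_\infty$, by \eqref{eq:average} and by spectral averaging for $B$. Approximating $\tilde\tau$ by such functions $g$ in $L^1(d\lambda)$ completes the proof.
\end{proof}

\begin{ex}[Strictly convex domains]\label{ex:convex}
Let $\Omega$ be strictly convex and $\tau$ continuous. Suppose that $d_\lambda$ is differentiable at $\xi$, and let $\beta\in\Pi_\lambda(\xi)$. Choose an outer normal $v$ at $\beta$ with dual norm $1$. Then $d_\lambda(\xi')\le\langle v,\beta-\xi'\rangle$ on $\Omega$, with equality at $\xi$. Hence $v=-\nabla d_\lambda(\xi)$, and strict convexity determines $\beta=:\beta_\lambda(\xi)$ uniquely. By the theorems of Rademacher and Fubini, for almost every $\xi$,
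\[
\EE T_{\lfloor N\xi\rfloor}\to\int\tau(\beta_\lambda(\xi))\,\cN(d\lambda).
\]
\end{ex}

\begin{ex}[The cube]\label{ex:cube}
Give each face of $\Omega=(0,1)^d$ a constant temperature, and let $\tau$ be the temperature of a nearest face. By the lattice symmetries, the distance in $\|\cdot\|_\lambda$ to the hyperplane of a face is the Euclidean distance times a factor that is the same for all faces. If $\xi$ has a unique nearest face, then $\Pi_\lambda(\xi)$ lies in the interior of that face for every $\lambda$. So $T_{\lfloor N\xi\rfloor}$ converges in probability to the temperature of that face. The limiting profile is constant on each of the $2d$ pyramids that join a face to the centre.
\end{ex}

\appendix
\section{Products of random matrices}
We collect the two facts on random matrices used above. Let $\lambda\in(0,\infty)\setminus\cC$. The support of $A_0(\lambda)$ contains two different matrices $A,A'$. The products $A'A^{-1}$ and $A^{-1}A'$ are non-trivial unipotent matrices, one upper and one lower triangular. So the support generates a Zariski dense subgroup of $SL_2(\RR)$. In particular this subgroup is unbounded and strongly irreducible. Furstenberg's theorem \cite[Part A, Chapters II and III]{BL85} then states that $L(\lambda)>0$ and that $k^{-1}\EE\log|A_{0,k}(\lambda)v|\to L(\lambda)$ uniformly in unit vectors $v$. The following consequence is proved as in \cite{CKM87}.

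\begin{lemm}\label{lemm:Furst}
For compact $J\subset(0,\infty)\setminus\cC$ there are $s,c,C>0$ such that $\EE|A_{0,k}(\lambda)v|^{-s}\le Ce^{-ck}$ for all $k\ge0$, $\lambda\in J$ and unit vectors $v$.
\end{lemm}
\begin{proof}
For $\lambda\in J$ choose $k_0$ with $\inf_v\EE\log|A_{0,k_0}v|>1$. This persists in a neighbourhood of $\lambda$. The logarithm is bounded, so there $\EE|A_{0,k_0}v|^{-s}\le1-s+Cs^2<1$ for small $s$. Iterate by independence, and cover $J$ by finitely many such neighbourhoods.
\end{proof}

We also use the central limit theorem for semisimple groups \cite{BQ16}, whose non-degeneracy statement goes back to \cite{GG96}. It concerns a compactly supported law on a connected semisimple real linear group, whose support generates a Zariski dense subsemigroup. The Cartan projection of the product of $k$ independent factors, centred and divided by $\sqrt k$, then converges to a \emph{non-degenerate} Gaussian law.

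\begin{lemm}\label{lemm:nondeg}
Let $\lambda\in(0,\infty)\setminus\cC$. Then $\sigma(\lambda)>0$, and $(Z(\lambda),Z(\lambda'))$ is non-degenerate for all but at most two $\lambda'\in(0,\infty)\setminus\cC$.
\end{lemm}
\begin{proof}
In $SL_2(\RR)$ the Cartan projection is the logarithm of the operator norm. By Lemmas \ref{lemm:CLT} and \ref{lemm:add}, the limiting covariances in the cited theorem are given by $\Sigma$. This proves $\sigma(\lambda)>0$.

For the second claim, consider the Zariski closure of the semigroup generated by the pairs $(A_0(\lambda),A_0(\lambda'))$ in $SL_2(\RR)\times SL_2(\RR)$. It is a group, and its Lie algebra projects onto both factors. By Goursat's lemma, this Lie algebra is either the whole product or the graph of an automorphism of $\mathfrak{sl}_2(\RR)$. In the first case the cited theorem applies. In the second case the automorphism conjugates $\operatorname{Ad}A_0(\lambda)$ to $\operatorname{Ad}A_0(\lambda')$. Since $\operatorname{tr}\operatorname{Ad}A=(\operatorname{tr}A)^2-1$, we get $|2+\eta-\lambda m|=|2+\eta-\lambda'm|$ for every $(m,\eta)$ in the support. This leaves at most two values of $\lambda'$.
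\end{proof}

\begin{thebibliography}{DDHS17}
\bibitem[AH11]{AH11} O.~Ajanki and F.~Huveneers. Rigorous scaling law for the heat current in disordered harmonic chain. \emph{Comm. Math. Phys.}, 301:841--883, 2011.

\bibitem[AM93]{AM93} M.~Aizenman and S.~Molchanov. Localization at large disorder and at extreme energies: an elementary derivation. \emph{Comm. Math. Phys.}, 157:245--278, 1993.

\bibitem[BL85]{BL85} P.~Bougerol and J.~Lacroix. \emph{Products of Random Matrices with Applications to Schr\"odinger Operators}. Birkh\"auser, 1985.

\bibitem[BLR00]{BLR00} F.~Bonetto, J.~L. Lebowitz, and L.~Rey-Bellet. Fourier's law: a challenge to theorists. In \emph{Mathematical Physics 2000}, pages 128--150. Imperial College Press, 2000.

\bibitem[BM22]{BM22} S.~Becker and A.~Menegaki. The optimal spectral gap for regular and disordered harmonic networks of oscillators. \emph{J. Funct. Anal.}, 282:109286, 2022.

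\bibitem[BMY23]{BMY23} S.~Becker, A.~Menegaki, and J.~Yu. Spectral analysis and phase transitions for long-range interactions in harmonic chains of oscillators. arXiv:2309.00945, 2023.

\bibitem[BQ16]{BQ16} Y.~Benoist and J.-F. Quint. Central limit theorem for linear groups. \emph{Ann. Probab.}, 44:1308--1340, 2016.

\bibitem[CKM87]{CKM87} R.~Carmona, A.~Klein, and F.~Martinelli. Anderson localization for Bernoulli and other singular potentials. \emph{Comm. Math. Phys.}, 108:41--66, 1987.

\bibitem[CL71]{CL71} A.~Casher and J.~L. Lebowitz. Heat flow in regular and disordered harmonic chains. \emph{J. Math. Phys.}, 12:1701--1711, 1971.

\bibitem[DDHS17]{DDHS17} W.~De~Roeck, A.~Dhar, F.~Huveneers, and M.~Sch\"utz. Step density profiles in localized chains. \emph{J. Stat. Phys.}, 167:1143--1163, 2017.

\bibitem[Dha08]{Dha08} A.~Dhar. Heat transport in low-dimensional systems. \emph{Adv. Phys.}, 57:457--537, 2008.

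\bibitem[DL08]{DL08} A.~Dhar and J.~L. Lebowitz. Effect of phonon-phonon interactions on localization. \emph{Phys. Rev. Lett.}, 100:134301, 2008.

\bibitem[Duc17]{Duc17} R.~Ducatez. A forward--backward random process for the spectrum of 1D Anderson operators. arXiv:1711.11302, 2017.

\bibitem[GG96]{GG96} I.~Ya. Goldsheid and Y.~Guivarc'h. Zariski closure and the dimension of the Gaussian law of the product of random matrices. I. \emph{Probab. Theory Related Fields}, 105:109--142, 1996.

\bibitem[HG26]{HG26} I.~F. Herrera-Gonz\'alez. Controlling thermal conductivity in harmonic chains with correlated mass and bond disorder: analytical approach. arXiv:2601.09683, 2026.

\bibitem[JZ19]{JZ19} S.~Jitomirskaya and X.~Zhu. Large deviations of the Lyapunov exponent and localization for the 1D Anderson model. \emph{Comm. Math. Phys.}, 370:311--324, 2019.

\bibitem[Kes93]{Kes93} H.~Kesten. On the speed of convergence in first-passage percolation. \emph{Ann. Appl. Probab.}, 3:296--338, 1993.

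\bibitem[MI70]{MI70} H.~Matsuda and K.~Ishii. Localization of normal modes and energy transport in the disordered harmonic chain. \emph{Prog. Theor. Phys. Suppl.}, 45:56--86, 1970.

\bibitem[Ope26]{Ope26} OpenAI. Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three. Preprint, github.com/openai/math, 2026.

\bibitem[RLL67]{RLL67} Z.~Rieder, J.~L. Lebowitz, and E.~Lieb. Properties of a harmonic crystal in a stationary nonequilibrium state. \emph{J. Math. Phys.}, 8:1073--1078, 1967.

\bibitem[SW86]{SW86} B.~Simon and T.~Wolff. Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians. \emph{Comm. Pure Appl. Math.}, 39:75--90, 1986.

\bibitem[Tal95]{Tal95} M.~Talagrand. Concentration of measure and isoperimetric inequalities in product spaces. \emph{Publ. Math. IH\'ES}, 81:73--205, 1995.

\bibitem[Zer98]{Zer98} M.~P.~W. Zerner. Directional decay of the Green's function for a random nonnegative potential on $\ZZ^d$. \emph{Ann. Appl. Probab.}, 8:246--280, 1998.
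\end{thebibliography}
\end{document}
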